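# On the validity of the nonlinear Quantum Boltzmann Equation in the weak-coupling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ initially independent quantum particles in the weak-coupling regime. For Schwartz potentials with zero mean and for short macroscopic times, we prove that the Wigner transforms of the reduced density matrices converge to tensor powers of the solution of the nonlinear Boltzmann equation with the Born cross section. The result concerns the exact dynamics and makes no assumption on the state at positive times. Convergence was previously known for a subseries of the perturbative expansion, term by term, or conditionally on regularity bounds. We control the remainder by approximating in norm a purification of the whole $N$-particle state.

## 1. Introduction.

For classical hard spheres, the Boltzmann equation was derived for short times by Lanford [L], and on the lifespan of a regular solution by Deng, Hani and Ma [DHM]. Weak-coupling kinetic limits are also known for one quantum particle in a random medium [EY] and for classical nonlinear waves [DH]. For interacting quantum particles far from equilibrium, the problem has remained open even for short times.

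Benedetto, Castella, Esposito and Pulvirenti [BCEP1] expanded the BBGKY hierarchy and proved that a subseries converges to the solution of the Boltzmann equation. They later showed [BCEP2] that, for potentials with zero mean, each discarded term tends to zero. These results do not bound the sum of the discarded terms, so they do not identify the limit of the dynamics. Chen and Holmer [CH] obtain the limit, again for zero-mean potentials, by assuming positivity and uniform regularity bounds for the marginals throughout the time interval. For fermions, we mention the formal derivation [ESY] and the recent theorem [MNST] on equilibrium time correlations.

In this paper we prove convergence of the exact dynamics, with hypotheses on the potential and the initial datum only. The precise statement is Theorem 3.1. The proof combines a bound on all graphs of order up to $c\log^2N$ (Proposition 3.2) with an estimate of the remainder (Proposition 3.3). Its limitations and the origin of the tools are discussed at the end of Section 3. We close this section with the model and its expansion.

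Let $\phi$ be a real even potential on $\mathbb R^3$, with $\hat\phi(\xi)=\int\phi(x)e^{-i\xi\cdot x}dx$. The density matrix solves
$$
i\varepsilon\partial_t\rho=\Big[-\frac{\varepsilon^2}2\sum_i\Delta_i+\sqrt\varepsilon\sum_{i<j}\phi\Big(\frac{x_i-x_j}\varepsilon\Big),\rho\Big],\qquad \rho(0)=\gamma^{\otimes N},\qquad N=\varepsilon^{-3}.\tag{1.1}
$$
Here $\gamma\ge0$ has trace one. We write $f_0^\varepsilon$ for its Wigner transform, and $f_j^N(t)$ for that of the $j$-particle marginal of $\rho(t)$.

From now on we use microscopic lengths, the time $s=t/\varepsilon$, and the interaction picture. Put $\lambda=\sqrt\varepsilon$, $p=-i\nabla$ and $x(s)=x+sp$. The pair $e=\{i,j\}$ interacts through $\lambda U_e(s)$, where $U_e(s)=\phi(x_i(s)-x_j(s))$. The Wigner transform is defined by
$$
F(\zeta,\eta):=\operatorname{Tr}\gamma\,e^{i(\varepsilon\zeta\cdot x+\eta\cdot p)}=\int f_0^\varepsilon(x,v)e^{i(\zeta\cdot x+\eta\cdot v)}dx\,dv.
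$$
A Schwartz test function $\varphi=\int\tilde\varphi\,e^{i(\zeta\cdot x+\eta\cdot v)}d\zeta d\eta$ corresponds at time $t$ to the observable
$$
A=\int\tilde\varphi(\zeta,\eta)\,e^{i(\varepsilon\zeta\cdot x(t/\varepsilon)+\eta\cdot p)}d\zeta\,d\eta.
$$
We normalize $\|\tilde\varphi\|_{L^1}\le1$, so that $\|A\|\le1$.

By a *graph* $G$ we mean a multigraph without loops, with $n$ vertices (particles) and $m$ edges (interactions). Each edge has a time $s_e$ and a colour, *ket* or *bra*. The order $\prec$ lists the ket edges by increasing time, then the bra edges by decreasing time. Between the two groups we allow at most two *insertions* of $A$ or $A^*$, each acting on one vertex. The amplitude is
$$
\mathcal A_G=N^n\operatorname{Tr}\Big(\gamma^{\otimes n}\prod_eU_e(s_e)\Big),\tag{1.2}
$$
where the factors, including any insertions, are ordered from right to left by $\prec$.

Orient the edges, and let $\xi_{ie}=\pm\xi_e$ at the two ends of $e$ and $\xi_{ie}=0$ elsewhere. The Weyl relations give
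$$
\mathcal A_G=N^n\int\prod_e\frac{\hat\phi(\xi_e)\,d\xi_e}{(2\pi)^3}\;e^{i\Theta}\prod_iF(\zeta_i,\eta_i),\tag{1.3}
$$
$$
\varepsilon\zeta_i=\sum_e\xi_{ie},\qquad\eta_i=\sum_es_e\xi_{ie},\qquad\Theta=\frac12\sum_i\sum_{e'\prec e}(s_e-s_{e'})\,\xi_{ie}\cdot\xi_{ie'}.
$$
An insertion adds an integration against $\tilde\varphi$ or its conjugate, shifts $\zeta_i,\eta_i$ by constants, and adds to $\Theta$ an affine function of $\xi$. Our estimates are unaffected by these changes.

The term of order $m$ in the Duhamel expansion of $\int f_1^N(t)\varphi$, with each factor $N-j$ replaced by $N$, is
$$
\mathcal I_m=(i\lambda)^m\sum_{e_1,\dots,e_m}N^{n-1}\int_{t/\varepsilon>s_1>\dots>s_m>0}\operatorname{Tr}\gamma^{\otimes n}\big[U_{e_m}(s_m),\dots[U_{e_1}(s_1),A]\big].\tag{1.4}
$$
One starts with particle 1, which carries $A$. Each $e_l$ either joins a particle already present to a new one (a *creation*), or joins two particles already present. These are the operators $C$ and $T$ of [BCEP1]. Expanding the commutators produces the colourings of a connected graph. The subseries of [BCEP1] consists of the sequences in which each creation is followed at once by a second interaction of the same pair, and nothing else occurs.

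## 2. Heuristic considerations.

This section only explains the plan of the proof. Let the times range over $[0,T]$, with $T=t_0/\varepsilon$.

For two particles joined by two edges, the decay of $F$ forces $|s_1-s_2|\lesssim1/|\xi|$. One time remains free, and the contribution is $N\lambda^2T=Nt_0$. The same count applies to a *double tree*, that is, a tree with every edge doubled. These graphs produce the Boltzmann equation.

In a general connected graph there are two ways to fix times. The decay of $F$ fixes one time for each vertex but the first, at the price $|\hat\phi(\xi)|/|\xi|$. This is where the zero mean is needed. Alternatively, the oscillation of $e^{i\Theta}$ fixes one time for each independent cycle. The better of these bounds leaves at most $m/2$ free times. Moreover, a vertex with three available edges fixes two times. This gain pays for the number of graphs as long as $m\le c\log^2N$.

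The series must therefore be truncated, and its remainder contains the unknown state. We avoid that remainder by approximating a wave function, for which errors are propagated unitarily. The wave function has the form $e^S$, where $S$ is a sum of connected graphs, regarded as a polynomial in Gaussian variables. Truncating $S$ at order $\log N$ should leave an error of size $t_0^{c\log N}$, which is a large negative power of $N$.

The difficulty is that $S$ has size $N$. The error must be small for the measure with density $|e^S|^2$, which is far from Gaussian and need not even be finite. We shall represent a cut-off version of this measure as the law of a diffusion, and expand the diffusion in its driving noise. That expansion contains only the graphs (1.2), with $O(\log^2N)$ edges and a constant which is small with $t_0$.

## 3. Convergence.

Our main result is the following.

**Theorem 3.1.** *Let $\phi\in\mathcal S(\mathbb R^3)$ be real and even, with $\int\phi=0$, and suppose that $f_0^\varepsilon\to f_0$ in $\mathcal S(\mathbb R^6)$. There is $t_0>0$, depending on $\phi$ and $f_0$, such that the solution of (1.1) satisfies*
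$$
\lim_{N\to\infty}f_j^N(t)=f(t)^{\otimes j}\quad\text{in }\mathcal S'(\mathbb R^{6j})
$$
*for all $j\ge1$ and $0\le t\le t_0$. Here $f$ is the solution with datum $f_0$, given by its convergent Duhamel series, of*
$$
(\partial_t+v\cdot\nabla_x)f=\int_{\mathbb R^3}dv_1\int_{\mathbb S^2}d\omega\,B(\omega,v-v_1)(f'f_1'-ff_1),\tag{3.1}
$$
$$
B(\omega,w)=\frac1{8\pi^2}|\omega\cdot w|\,|\hat\phi((\omega\cdot w)\omega)|^2.
$$

**Remarks.** Every Schwartz probability density $f_0$ is admissible. The corresponding mixture of coherent states has $f_0^\varepsilon=f_0*(\pi\varepsilon)^{-3}e^{-(x^2+v^2)/\varepsilon}$.

The argument applies in every dimension $d\ge3$, with $N=\varepsilon^{-d}$ and the corresponding Born cross section.

*Proof.* We establish three propositions and then combine them. Throughout, $t_0\le1$ and $T=t_0/\varepsilon$. The constants $c,C$ may depend on $\phi$ and $f_0$, but not on $t_0$ or $N$. We take $N$ large depending on $t_0$, so that $N^{1/4}\le T\le N^{1/3}$.

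An ordering of the vertices of a connected graph is *connected* if every vertex $i$ but the first has a number $d_i\ge1$ of *back edges*, meaning edges to earlier vertices. Define
$$
k(G)=\frac m2-n+1,\qquad r(G)=\max_{\text{connected orderings}}\#\{i:d_i\ge3\}.
$$
In $\int|\mathcal A_G|$, each time is either integrated over $[0,T]$ or *frozen* at an arbitrary value in that interval.

**Proposition 3.2 (Uniform bound).** *If $G$ is connected and $m\le c\log^2N$, then*
$$
\lambda^m\int|\mathcal A_G|\le CN(C\sqrt{t_0})^m\,T^{-(r+|k|)/4}.\tag{3.2}
$$
*Moreover, summing over isomorphism classes of connected graphs with $m$ edges,*
$$
\sum_G\lambda^m\int|\mathcal A_G|\le CN(C\sqrt{t_0})^m.\tag{3.3}
$$

*Proof.* The case $m=0$ is immediate.

*Step 1: decay.* We show that
$$
\int|\mathcal A_G|\le NC^mT^{m/2+k-r}.\tag{3.4}
$$
Take an ordering which realizes $r$. Choosing one back edge at each $i>1$ gives a spanning tree. In (1.3), use as variables $\zeta_2,\dots,\zeta_n$ and the momenta off the tree. The Jacobian turns $N^n$ into $N$. Bound the first factor $F$ by a constant, and the others by $C\langle\zeta_i\rangle^{-4}\langle\eta_i\rangle^{-3}$.

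Integrate the times of the back edges of $2,3,\dots,n$, in this order. When $i$ is reached, these times occur only in $\langle\eta_i\rangle^{-3}$. Uniformly in $b$,
$$
\int\langle b+s\xi\rangle^{-2}ds\le\frac\pi{|\xi|},\qquad\iint\langle b+s\xi+s'\xi'\rangle^{-3}ds\,ds'\le\frac{2\pi}{|\xi\wedge\xi'|}.\tag{3.5}
$$
If $d_i\le2$, apply the first inequality to the tree edge and use $|\hat\phi(\xi)|\le C|\xi|$. If $d_i\ge3$, apply the second to two back edges off the tree; the function $\hat\phi(\xi)\hat\phi(\xi')/|\xi\wedge\xi'|$ is integrable. If some selected times are frozen, use instead the first inequality or the trivial bound by 1.

The remaining $m-(n-1)-r$ times give at most $T$ each. This proves (3.4).

*Step 2: oscillation.* For a set $H$ of edges, let $\operatorname{rk}H$ be the size of a spanning forest, and put $\operatorname{ex}H=|H|-2\operatorname{rk}H$. We show that
$$
\int|\mathcal A_G|\le NC^m\prod_i(\deg_Hi)!\;\,T^{m/2+k-\operatorname{ex}H}.\tag{3.6}
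$$
Split the time domain according to the order of the edges of $H$ at each vertex. There are at most $\prod_i(\deg_Hi)!$ pieces. Fix a nonempty piece, and a total order on $H$ inducing these local orders.

Scan $H$ in this order, and let $e_1,\dots,e_\nu$ be the edges which close a cycle. The other edges form a forest, which we complete to a spanning tree of $G$. Change variables as in Step 1 and integrate first over $w_l=\xi_{e_l}$. The momentum $w_l$ circulates in a cycle made of $e_l$ and earlier edges of $H$.

Let $K$ range over the components of $H$, including isolated vertices. The sum $\eta_K=\sum_{i\in K}\eta_i$ involves only edges leaving $K$. It is therefore independent of $w$ and of the times in $H$. We decompose the factors depending on $w$ as follows.

- On the forest, $\hat\phi$ is the Fourier transform of an integrable function.
- On $e_l$, the Schwartz function $\hat\phi(w_l)$ is an integrable superposition of the functions $e^{-|w_l-b|^2/2+iy\cdot w_l}$.
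- The function $\langle\eta_K\rangle^2\prod_{i\in K}F(\zeta_i,\eta_i)$ is the Fourier transform, in the variables $\eta_i$, of a function with $L^1$ norm at most $C^{|K|}\prod_{i\in K}\langle\zeta_i\rangle^{-4}$.

Let $\Theta_2$ be the real symmetric $\nu\times\nu$ matrix of the part of $\Theta$ quadratic in $w$, and let $M=1-2i\Theta_2$. Since $\operatorname{Re}M^{-1}\ge0$, the resulting Gaussian integral is at most $C^\nu|\det M|^{-3/2}$, uniformly in the centres and linear phases.

Let $M_l$ be the leading $l\times l$ block of $M$, and $\mu_l=\det M_l/\det M_{l-1}$. There is a vector $y$ with $y_l=1$ and $M_ly=(0,\dots,0,\mu_l)$. Hence $\operatorname{Re}\mu_l=|y|^2\ge1$.

A flow generated by $w_1,\dots,w_l$ vanishes after $e_l$ and has zero divergence. For such a flow, the coefficient of $s_{e_l}$ in $\Theta$ is
$$
\frac12\sum_i\xi_{ie_l}\cdot\sum_{e\prec e_l}\xi_{ie}=-|w_l|^2.
$$
Thus $\mu_l-2is_{e_l}$ depends only on the times of earlier edges. We integrate $\prod_l|\mu_l|^{-3/2}$ over $s_{e_\nu},\dots,s_{e_1}$, dropping the order constraints, and obtain at most $C^\nu$. For a frozen time we use $|\mu_l|\ge1$.

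Finally, the factors $\langle\eta_K\rangle^{-2}$ fix the $n-1-\operatorname{rk}H$ times of the tree edges outside $H$, as in Step 1. The number of remaining times is $m-n+1-\operatorname{ex}H$, which proves (3.6).

*Step 3: choice of $H$.* Suppose $k>0$. Since $\operatorname{ex}G=2k$, there is an inclusion-minimal $H$ with $\operatorname{ex}H\ge2k$. Deleting an edge lowers the excess by at most one, and deleting a minimal cut of size one or two does not lower it. Hence $\operatorname{ex}H=2k$, and each nontrivial component of $H$ is 3-edge-connected and has excess at least one. There are at most $2k$ such components.

We bound the number $n_3$ of vertices of degree three in $H$. In a nontrivial component $K$, choose a maximal set $I$ of pairwise nonadjacent vertices of degree three such that $K\setminus I$ is connected. Any other vertex of degree three is either one of at most $3|I|$ neighbours of $I$, or a cut vertex of $K\setminus I$. In the latter case it is an end of a bridge.

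Contracting the 2-edge-connected pieces of $K\setminus I$ gives a tree whose edges are the bridges. If this tree is not a point, each node of degree at most two receives an edge from $I$. There are therefore at most $6|I|$ bridges, and $K$ has at most $16|I|$ vertices of degree three.

Now build a connected ordering of $G$ in which, on first reaching $K$, we list all of $K\setminus I$ and then the rest of $I$. All vertices of $I$, except possibly the first one reached, have at least three back edges. So $n_3\le16(r+2k)$.

The sum of $\deg_Hi-4$ over the nonisolated vertices is at most $4k$. Consequently $\sum_i(\deg_Hi-4)_+\le4k+n_3$, and
$$
\prod_i(\deg_Hi)!\le24^n\,m^{36(r+k)}.
$$
Use (3.4) if $k\le r/2$, and (3.6) otherwise. In both cases the exponent of $T$ is at most $m/2-(r+|k|)/3$. Since $m^{36}\le T^{1/12}$, we obtain (3.2).

*Step 4: counting.* Perform the following operations as long as possible: delete a vertex of degree one; merge two parallel edges; suppress a vertex of degree two with distinct neighbours. The result $G^*$ is a point, or a simple graph with $h$ vertices and minimum degree at least three. The graph $G$ contains a subdivision of $G^*$.

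By [KW], a connected simple graph with $h$ vertices and minimum degree at least three has a spanning tree with at least $h/4+2$ leaves. List the inner vertices of this tree in a connected order, and then the leaves in random order. With probability at least $1/3$, a given leaf comes after its parent and two other chosen neighbours. Thus $r(G^*)\ge h/12$.

To lift an ordering to $G$, insert each subdivided edge after its earlier end, and append the remaining vertices in a connected order. This gives $h\le12r(G)$.

The number of simple graphs with $h$ vertices and $b\le m$ edges is at most
$$
\frac{h^{2b}}{b!}\le2^b\frac{(h\sqrt m)^{2b}}{(2b)!}\le2^me^{h\sqrt m}.
$$
To recover $G$, one attaches pendant edges, duplicates edges, and subdivides edges. This history is a plane forest with $O(m)$ nodes of finitely many types, rooted at the vertices and edges of $G^*$. There are at most $C^m$ histories.

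Hence at most $C^me^{12r\sqrt m}$ graphs have given $m$ and $r$, including the choices of colours, insertions and frozen edges. If $c$ is small, then $e^{12\sqrt m}\le T^{1/8}$, and summing (3.2) gives (3.3). $\square$

We now turn to the dynamics. Let $\mathfrak h$ be the space of Hilbert–Schmidt operators on $L^2(\mathbb R^3)$, on which observables act by left multiplication. Put $\psi=(N\gamma)^{1/2}\in\mathfrak h$. Let $\Psi^N$ be the evolution, at time $t/\varepsilon$, of the unit vector $(\psi/\sqrt N)^{\otimes N}$. It gives the same expectations as $\rho(t)$. Also, $\mathcal A_G=\langle\psi^{\otimes n},\prod_eU_e(s_e)\psi^{\otimes n}\rangle$.

For a sufficiently large constant $C_*$, set
$$
\kappa=C_*\sqrt{t_0},\qquad L=\Big\lceil\frac{50\log N}{\log(1/\kappa)}\Big\rceil,\qquad\text{so that }\kappa^L\le N^{-50}.
$$

**Proposition 3.3 (Estimate of the remainder).** *If $t_0$ is small and $t\le t_0$, then $|\mathcal I_m|\le C\kappa^m$ for $m\le L$, and*
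$$
\Big\|\Big(\frac1N\sum_{i=1}^NA_i-\sum_{m=0}^L\mathcal I_m\Big)\Psi^N\Big\|\le CN^{-1/4}.\tag{3.7}
$$

*Proof. Step 1: Gaussian representation.* For fixed $N$ and $t$, compress $U$ and $A$ by finite-rank projections on $\mathfrak h$ which fix $\psi$ and increase to the identity. The vector $\Psi^N$ converges. So do the finitely many amplitudes with $m\le c\log^2N$, uniformly in their times. Thus (3.3) persists for large rank, and we may assume $\mathfrak h=\mathbb C^D$, provided that no constant depends on $D$.

In the symmetric Fock space over $\mathfrak h$, let
$$
i\partial_s\Psi_s=\frac\lambda2\,(a^*)^{\otimes2}\cdot U(s)\,a^{\otimes2}\,\Psi_s,\qquad a\Psi_0=\psi\Psi_0,\qquad\|\Psi_0\|=1.
$$
The dot denotes bilinear contraction. The particle number is Poisson with mean $N$, so $\|a\Psi_s\|=\sqrt N$ and $\|a^{\otimes2}\Psi_s\|=N$. The $N$-particle component of $\Psi_{t/\varepsilon}$ is $\pi_N^{1/2}\Psi^N$, with $\pi_N\ge cN^{-1/2}$.

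Let $W_\theta$, $0\le\theta\le1$, be a Brownian motion in $\mathbb C^D$, with $\mathbb E|W_\theta^l|^2=\theta$ for each coordinate. Put $Z_\theta=\bar\psi+W_\theta$ and $z=Z_1$. In the Bargmann representation [B], Fock space consists of the square-integrable entire functions of $z$, and
$$
a^*=z,\qquad a=\psi+\partial,\qquad\Psi_0=1.
$$
We write $\nabla$ and $\Delta$ for the real gradient and Laplacian, and $|\cdot|$ for the Hilbert–Schmidt norm of a tensor. A functional $\Xi$ of the path is differentiated in $z$ with the independent bridge $W_\theta-\theta W_1$ held fixed. Then
$$
\mathbb E[\bar z\,\Xi]=\mathbb E[(\psi+\partial)\Xi],\qquad\mathbb E[z\,\Xi]=\mathbb E[(\bar\psi+\bar\partial)\Xi].\tag{3.8}
$$

*Step 2: truncated series.* "Order" means the power of $\lambda$, with $N,T,\psi$ held fixed, and $\{\cdot\}_j$ denotes the part of order $j$. Define recursively the holomorphic polynomial $S=\sum_{j=1}^LS_j(s,z)$ by $S|_{s=0}=0$ and
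$$
i\partial_sS=\frac\lambda2z^{\otimes2}\cdot U(s)Y',\qquad Y:=(\psi+\partial S)^{\otimes2}+\partial^2S=Y'+Y'',\tag{3.9}
$$
where $Y'$ collects the orders less than $L$. Up to order $L$, $e^S$ is the Dyson series of $\Psi_s$.

For each $s$, define through formal power series the real polynomial
$$
V(\theta,y)=\sum_{j=1}^LV_j,\qquad V_j=\big\{\log\mathbb E\,|e^{S(y+W_{1-\theta})}|^2\big\}_j.
$$
We have $V(1,\cdot)=2\operatorname{Re}S$. Since the Dyson series preserves the norm at each order, $V(0,\bar\psi)=0$. The heat equation gives
$$
\partial_\theta V+\tfrac14\Delta V+\tfrac14|\nabla V|^2=R:=\tfrac14\sum_{j+j'>L}\nabla V_j\cdot\nabla V_{j'}.\tag{3.10}
$$
Consider the diffusion, defined up to explosion,
$$
X_\theta=Z_\theta+\frac12\int_0^\theta\nabla V(\theta',X_{\theta'})\,d\theta',\tag{3.11}
$$
and its recursively defined approximation
$$
\tilde X=Z+\sum_{j=1}^Lu_j,\qquad u_j(\theta)=\frac12\int_0^\theta\{\nabla V(\theta',\tilde X_{\theta'})\}_j\,d\theta'.
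$$
Finally, put $Q=z\cdot A(\psi+\partial S)|_{s=t/\varepsilon}=\sum_{j=0}^LQ_j$.

*Step 3: moments.* Let $P$ be one of $S,\partial_sS,V,\partial_sV,Q$, or one of their parts of fixed order. Its time parameters may differ from those of $\tilde X$. With $\ell=\lceil\log N\rceil$, we claim that
$$
\Big\|\Big(\sum_{b\ge0}\frac1{b!}\big|\{\nabla^bP(\tilde X_\theta)\}_i\big|^2\Big)^{1/2}\Big\|_{L^{80}}\le CN\kappa^i,\tag{3.12}
$$
$$
\big\|\,\|\{\nabla^2V(\theta,\tilde X_\theta)\}_i\|_{\rm op}\big\|_{L^{2\ell}}\le C\kappa^i\qquad(1\le i\le L),\tag{3.13}
$$
$$
|\mathbb E\{Q(\tilde X_1)\}_i|\le CN\kappa^i,\qquad\operatorname{Var}\{Q(\tilde X_1)\}_i\le CN\kappa^{2i}.\tag{3.14}
$$

Label and orient the edges, so that graphs have no symmetries. Write each term of order $m$ as $\lambda^m/m!$ times a sum over labelled graphs. Products preserve this form, because the binomial coefficients count the distributions of the labels.

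A vertex carrying only ket edges, or only bra edges, may be *open*. This means that the vector $\psi$ on the opposite side of the scalar product is replaced by $\bar z$. Setting $z=\bar\psi$ closes the vertex. Contracting $\partial$ with $\bar\partial$ glues an open ket vertex to an open bra vertex, and produces an ordinary vertex of (1.2).

The polynomial $S$ is the sum of the connected ket graphs with all vertices open. Each edge has weight $-i/2$ and is integrated over $[0,s]$. Indeed, the latest edge either joins two components or closes a cycle, which is (3.9). In $Q$ one vertex carries $A$, and $Q_0$ is a single such vertex. The derivative $\partial_s$ freezes one time. By Wick's rule and the exponential formula, $V$ is the sum of the connected gluings of graphs of $S$ and $\bar S$, with weight $1-\theta$ per gluing. We call all these graphs *blocks*.

In complex notation, the drift in (3.11) is $\bar\partial V$. Substituting $\tilde X$ at an open vertex therefore has three possible effects. The vertex is closed, or it receives a Brownian factor, or it is glued to a new block whose parameter $\theta$ is integrated over part of $[0,1]$. Thus $P(\tilde X)$ is a sum over rooted trees of blocks. In $\nabla^bP(\tilde X)$, $b$ open vertices of the root are reserved for the derivatives.

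Now take the second moment in (3.12), the expected trace of the $2\ell$-th power in (3.13), or the moments in (3.14). Brownian vertices are glued by Wick's rule, with weights at most 1. Reserved vertices are glued with weight 2, since
$$
\nabla P\cdot\nabla P'=2(\partial P\cdot\bar\partial P'+\bar\partial P\cdot\partial P').
$$
In (3.12), the $b!$ orderings of these gluings cancel the factor $1/b!$. The outcome is a sum of amplitudes (1.2).

We bound the multiplicity of a labelled graph in this sum. Record at each vertex the operation which closed it and, if a new block was attached there, which side was the parent. Splitting the vertices accordingly recovers the blocks, the trees and their roots. It remains to number the trees. There are at most two ways in a second moment. In the trace the trees form a ring, so there are at most $4\ell\le2m$ ways.

Truncation at order $L$ only deletes terms. The total absolute coefficient of a labelled graph is therefore at most $C^{m+1}\lambda^m/m!$. An isomorphism class has at most $2^mm!$ labelled oriented representatives.

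A connected graph with $i$ edges has at most $i+1$ vertices. Hence $\deg P\le L+1$. Also, $\{\nabla^bP(\tilde X)\}_i$ has degree at most $i+1$ in $W$, and vanishes for $i>3L^2$. If $\kappa$ is small, all our graphs satisfy
$$
m\le\max(6L^2,2\ell L)\le c\log^2N.
$$
They have at most two components in (3.12), and they are connected in (3.13) and (3.14).

Applying (3.3) to each component gives (3.14). It gives (3.13) because $N^{1/(2\ell)}\le C$, and it gives (3.12) in $L^2$. To reach $L^{80}$ we use Gaussian hypercontractivity [J]: a polynomial of degree at most $n$, with values in a Hilbert space, satisfies $\|\cdot\|_{L^{80}}\le79^{n/2}\|\cdot\|_{L^2}$. All factors $C^i$ are absorbed in $C_*$.

*Step 4: the cutoff.* Put $[P]^2=\sum_b|\nabla^bP|^2/b!$. For a path $y$, define
$$
\mathcal K(y)=N^{-6}\sum_j\kappa^{-2j}\Big([Q_j]^2(y_1)+\sum_{\nu=0,1}\int_0^T\!ds\Big([\partial_s^\nu S_j]^2(y_1)+\int_0^1[\partial_s^\nu V_j]^2(\theta,y_\theta)\,d\theta\Big)\Big).
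$$
Let $0\le\chi_0\le1$ be smooth, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Set $\chi=\chi_0(\mathcal K(Z))$. This cutoff does not depend on $s$.

For degree at most $L+1$ we have $[\nabla P]\le\sqrt{L+1}\,[P]$. It follows that
$$
[P](y+h)\le e^{\sqrt{L+1}|h|}[P](y),\qquad|\nabla\chi|+|\nabla^2\chi|\le CL\,\mathbf 1_{1<\mathcal K\le2}.\tag{3.15}
$$
On $\{\mathcal K\le2\}$, the Sobolev inequality in $s$ bounds $[S_j]$ and $\|[V_j]\|_{L^2(d\theta)}$ by $2N^3\kappa^j$, for every $s\le T$. Therefore, on this set,
$$
|Q|+|\psi+\partial S|^2+|Y'|\le CN^6,\qquad|Y''|+\int_0^1|R|\,d\theta\le CLN^6\kappa^L\le N^{-43}.\tag{3.16}
$$

We claim that, for each $s$, outside an event of probability $CN^{-40}$, the process $X$ exists on $[0,1]$ and
$$
\sup_\theta|X_\theta-\tilde X_\theta|\le CN^{-10},\qquad\mathcal K(X)\le1.\tag{3.17}
$$
By (3.12), $\|\mathcal K(\tilde X)\|_{L^{40}}\le CLTN^{-4}\le N^{-1}$. The parts of $\nabla V(\tilde X)$ and $\nabla^2V(\tilde X)$ of order greater than $L$ have $L^{80}$ norm at most $CN^{-49}$. Call the first of these $\delta$, so that $\delta/2$ is the error in the drift when $\tilde X$ is inserted in (3.11). For the remaining part of the Hessian we use (3.13), taking $\kappa$ so small that $(C\kappa)^{2\ell}\le N^{-40}$.

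Markov's inequality now shows that, outside probability $CN^{-40}$,
$$
\mathcal K(\tilde X)\le\tfrac12,\qquad\int_0^1\|\nabla^2V(\tilde X)\|_{\rm op}\,d\theta\le2,\qquad\int_0^1|\delta|\,d\theta\le N^{-10}.
$$
As long as $h=X-\tilde X$ satisfies $|h|\le N^{-5}$, Taylor's formula and (3.15) give
$$
|\dot h|\le\big(\|\nabla^2V(\tilde X)\|_{\rm op}+CL^2N^{-5}[V](\tilde X)\big)|h|+|\delta|.
$$
Since $\int_0^1[V](\tilde X)\,d\theta\le CN^3$, Gronwall's lemma and continuity give the first bound in (3.17). The second follows from (3.15).

By Itô's formula and (3.10), with the integrands evaluated along $Z$,
$$
|e^{S(z)}|^2=\exp\Big(\int_0^1\nabla V\cdot dW-\frac14\int_0^1|\nabla V|^2d\theta+\int_0^1R\,d\theta\Big).
$$
Apply Girsanov's theorem with the drift stopped on leaving a ball, and let the radius increase. For every $\Xi\ge0$ supported in $\{\mathcal K\le2\}$, monotone convergence and (3.16) give
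$$
\mathbb E\big[|e^S|^2\,\Xi(Z)\big]\le(1+N^{-42})\,\mathbb E\,\Xi(X),\tag{3.18}
$$
where $\Xi(X)=0$ in case of explosion. In particular, by (3.17),
$$
\|\chi e^S\|^2\le1+N^{-42},\qquad\mathbb E\big[|e^S|^2\mathbf 1_{1<\mathcal K\le2}\big]\le CN^{-40}.\tag{3.19}
$$

*Step 5: comparison with the exact state.* Let $o(s)=\mathbb E[\bar\Psi_s\chi e^S]$. The function $\chi e^S$ and its derivatives in $z$ are bounded, so we may integrate by parts with (3.8). Using (3.9),
$$
\begin{aligned}
\dot o={}&\frac{i\lambda}2\,\mathbb E\Big[\overline{a^{\otimes2}\Psi}\cdot U\big(\chi Y+2\,\partial\chi\otimes(\psi+\partial S)+\partial^2\chi\big)e^S\Big]\\
&-\frac{i\lambda}2\,\mathbb E\Big[\big(\chi\,\overline{a^{\otimes2}\Psi}+2\,\overline{a\Psi}\otimes\bar\partial\chi+\bar\Psi\,\bar\partial^2\chi\big)\cdot UY'e^S\Big].
\end{aligned}
$$
The terms $\chi Y'$ cancel. Every other term contains $Y''$ or a derivative of $\chi$. By Cauchy–Schwarz, (3.15), (3.16) and (3.19),
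$$
|\dot o|\le CN\big(N^{-43}+LN^6N^{-20}\big)\le N^{-12}.
$$
The only bound on the exact state used here comes from conservation of particle number.

At $s=0$ we have $X=Z$, so $o(0)\ge1-CN^{-40}$. Together with (3.19) and $\|\Psi_s\|=1$, this gives
$$
\|\Psi_s-\chi e^S\|\le N^{-5},\qquad0\le s\le T.\tag{3.20}
$$

*Step 6: the observable.* Take $s=t/\varepsilon$, $\mathcal O=a^*\cdot Aa$ and $q=\mathbb EQ(\tilde X_1)$. By (3.14), both $|q|$ and $\operatorname{Var}Q(\tilde X_1)$ are at most $CN$.

A unit vector $\Phi$ with $N$ particles satisfies $\|\mathcal O^*\Phi\|\le N$ and $\|a\Phi\|=\sqrt N$. By (3.20) and (3.8),
$$
\begin{aligned}
\langle\Phi,(\mathcal O-q)\Psi_s\rangle={}&\mathbb E[\bar\Phi(Q-q)\chi e^S]\\
&+\mathbb E\big[\big(\overline{a\Phi}\cdot A\partial\chi-\bar\Phi\,\bar\partial\chi\cdot A(\psi+\partial S)\big)e^S\big]+O(N^{-4}).
\end{aligned}
$$
The second expectation is $O(N^{-4})$, as in Step 5. For the first, (3.15)–(3.18) give
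$$
\|(Q-q)\chi e^S\|^2\le4\operatorname{Var}Q(\tilde X_1)+1\le CN.
$$
Taking the supremum over $\Phi$, we find
$$
\Big\|\Big(\frac1N\sum_iA_i-\frac qN\Big)\Psi^N\Big\|\le C(N\pi_N)^{-1/2}\le CN^{-1/4}.
$$

It remains to identify $q$. Work with formal series, neglecting orders greater than $L$. The function
$$
J(\theta,y)=e^{-V(\theta,y)}\,\mathbb E\big[(Q|e^S|^2)(y+W_{1-\theta})\big]
$$
has polynomial coefficients and solves $\partial_\theta J+\frac14\Delta J+\frac12\nabla V\cdot\nabla J=0$. By Itô's formula, up to order $L$,
$$
\mathbb EQ(\tilde X_1)=J(0,\bar\psi)=\langle e^S,\mathcal Oe^S\rangle.
$$
The right side is the Dyson series of $\langle\Psi_s,\mathcal O\Psi_s\rangle$. Its term of order $m$ is $N\mathcal I_m$, since the coherent state has correlation functions $(N\gamma)^{\otimes n}$. Thus (3.14) gives $|\mathcal I_m|\le C\kappa^m$ for $m\le L$, and $|q/N-\sum_{m\le L}\mathcal I_m|\le C\kappa^L$. This proves (3.7). $\square$

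Write $f=\sum_{l\ge0}f^{(l)}$ for the Duhamel series of (3.1), where $f^{(l)}$ contains $l$ collisions. We use the following result [BCEP1, Theorem 3.1 and Propositions 3.2, 3.4].

*Suppose $\hat\phi\in L^1\cap L^\infty$ and $\int|\hat f_0(\zeta,\eta)|\,d\zeta d\eta+\int\sup_\eta|\hat f_0(\zeta,\eta)|\,d\zeta<\infty$. For small $t$, the series $\sum_lf^{(l)}$ converges uniformly to a solution of (3.1). The part with $l$ creations of the subseries described after (1.4), with datum $f_0$, is bounded uniformly in $x,v,\varepsilon$ and converges pointwise to $f^{(l)}$.*

The next statement is essentially the result of [BCEP2]. We deduce it under the present hypotheses.

**Proposition 3.4 (Term by term convergence).** *For each fixed $l$, $\mathcal I_{2l}\to\int f^{(l)}(t)\varphi$ and $\mathcal I_{2l+1}\to0$.*

*Proof.* By (3.2), only graphs with $r=k=0$ survive. For such a graph, every connected ordering has $d_i=2$ for all $i>1$. If the two back edges of $i$ led to different vertices, moving $i$ just after the earlier one would give a connected ordering with $d_i=1$. So the graph is a double tree.

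Root it at particle 1. Let $e_i,e_i'$ join $i$ to its parent, and put $\sigma_i=s_{e_i}-s_{e_i'}$ and $t_i=\varepsilon s_{e_i'}\in[0,t]$. Summing over $i$ and its descendants gives
$$
\sum_j\eta_j=\sigma_i\xi_{ie_i}+t_i\sum_j\zeta_j.
$$
In the variables $(t_i,\sigma_i,\zeta_i,\xi_{e_i})$, the integrand of $\lambda^mN^{-1}\int\mathcal A_G$ is therefore dominated by the integrable function
$$
C_m\prod_{i>1}|\hat\phi(\xi_{e_i})|\,\langle\sigma_i\xi_{e_i}\rangle^{-2}\langle\zeta_i\rangle^{-4}.
$$
This domination allows us to replace $f_0^\varepsilon$ by $f_0$.

At almost every point, the intervals with endpoints $s_{e_i},s_{e_i'}$ are disjoint for small $\varepsilon$. Hence only those sequences contribute in which the two edges of each pair are consecutive. Up to factors $(N-j)/N\to1$, they form the subseries of [BCEP1], and the quoted result applies. $\square$

We can now finish the proof of Theorem 3.1. Let $O_\varphi=N^{-1}\sum_iA_i$. Propositions 3.3 and 3.4, with dominated convergence in $m$, give
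$$
\Big\|\Big(O_\varphi-\int f(t)\varphi\Big)\Psi^N\Big\|\to0.
$$
Since $\|O_\varphi\|\le1$, it follows that
$$
\int f_j^N(t)\,\varphi_1\otimes\dots\otimes\varphi_j=\langle\Psi^N,O_{\varphi_1}\cdots O_{\varphi_j}\Psi^N\rangle+O(j^2/N)\longrightarrow\prod_{l=1}^j\int f(t)\varphi_l.
$$
Linear combinations of products are dense in $\mathcal S(\mathbb R^{6j})$, and $|\int f_j^N\varphi|\le\|\tilde\varphi\|_{L^1}$ uniformly in $N$. The theorem follows. $\square$

We end with some comments on the tools and on the scope of the result.

The exponential ansatz goes back to the coupled-cluster method [CK]. Equation (3.10) is a truncated Polchinski equation [P], and (3.11) is the associated Föllmer process [F]; see [BBD] for their relation. Truncation at logarithmic order followed by a stability argument, and the balance between the number of graphs and their smallness, are central in [DH]. Here such a stability argument is applied to an auxiliary classical diffusion, and the quantum evolution is controlled by unitarity.

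The conclusion of Theorem 3.1 concerns the full dynamics, but the theorem of [BCEP1] on the subseries has weaker hypotheses: it allows a nonzero mean, less regularity and $d=2$, and it gives pointwise convergence. We have not removed the zero-mean condition, which also appears in [BCEP2] and [CH]. Without it, the factor $1/|\xi|$ in (3.5) must be compensated by cancellations between ket and bra edges, which are unavailable for $S$ alone.

We also do not reach the whole lifespan of the kinetic solution, as [DHM] does for hard spheres, because our expansion of the state requires $\kappa$ to be small. Bose and Fermi statistics, which lead to the Uehling–Uhlenbeck equation, are not covered.
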